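# Volumes of hyperbolic 3-manifolds are not all rationally related

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the volumes of closed hyperbolic 3-manifolds span an infinite-dimensional vector space over $\mathbb Q$. This answers Question 23 of Thurston's 1982 list. We prove the same for spherical tetrahedra with dihedral angles in $\mathbb Q\pi$, which answers the rational simplex problem of Cheeger and Simons. We also obtain lower bounds that are powers of the modulus in the conjectures of Milnor and Chowla–Milnor. All three results follow from one determinant inequality.

## 1. Introduction

Jorgenson, Karlsson and Smajlović [JKS] evaluate twisted cosecant sums on the discrete circle. Such sums compute the Dirichlet values $L(k,\chi)$ with $\chi(-1)=(-1)^k$. As they remark, the values $\zeta(2n+1)$, which have the other parity, are far from understood. All $L$-values of the other parity are cyclotomic combinations of values, at rational angles, of the Clausen functions

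$$\mathrm{Cl}_k(\theta)=\sum_{n\ge1}\frac{\sin n\theta}{n^k}\quad(k\text{ even}),\qquad \mathrm{Cl}_k(\theta)=\sum_{n\ge1}\frac{\cos n\theta}{n^k}\quad(k\text{ odd}).$$

These are iterated integrals of $\csc^2(\theta/2)$. Here one expects linear independence instead of closed formulas. For $k=2$ the values are hyperbolic volumes, and the expectation leads to three old problems.

### Hyperbolic volumes

Thurston [Th, Question 23] asked for a proof that volumes of hyperbolic 3-manifolds are not all rationally related. Neumann [Ne, §1.1] records that even the volumes of all scissors congruence classes with zero Dehn invariant were not known to span a space of dimension greater than one, in either $\mathbb H^3$ or $\mathbb S^3$.

The closest results I know concern single numbers. Calegari, Dimitrov and Tang [CDT] proved that $1,\zeta(2),L(2,\chi_{-3})$ are linearly independent over $\mathbb Q$. The recent irrationality of Catalan's constant ([OA]; see the account in [La]) makes the volume of the Whitehead link complement irrational. Neither gives two volumes with irrational ratio.

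**Theorem A.** *The volumes of closed orientable hyperbolic 3-manifolds span an infinite-dimensional $\mathbb Q$-vector space.*

### Spherical volumes

In 1973 Cheeger and Simons [CS] asked whether a spherical tetrahedron with dihedral angles in $\mathbb Q\pi$ must have volume in $\mathbb Q\pi^2$. They expected a negative answer. See [KR] for the problem and for families in which the volume does lie in $\mathbb Q\pi^2$.

**Theorem B.** *The volumes of spherical tetrahedra with all dihedral angles in $\mathbb Q\pi$ span an infinite-dimensional $\mathbb Q$-vector space. In particular, they are not all rational multiples of $\pi^2$.*

Thus both spaces considered by Neumann have infinite dimension. Theorems 4.1 and 5.1 below are quantitative versions for explicit families.

### Clausen, Hurwitz and Dirichlet values

Let $q\ge3$. Milnor [M1] conjectured that the numbers $\mathrm{Cl}_2(2\pi a/q)$, with $0<a<q/2$ and $(a,q)=1$, are linearly independent over $\mathbb Q$. Let $V_k^-(q)$ be the $\mathbb Q$-span of

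$$\zeta(k,a/q)-(-1)^k\zeta(k,1-a/q),\qquad 0<a<q,\quad (a,q)=1.$$

The Chowla–Milnor conjecture [M2] predicts $\dim V_k^-(q)=\varphi(q)/2$. The best bound I know is $(1/\log2-o(1))\log q$, due to Lai and Li [LL].

**Theorem C.** *Fix $k\ge2$.*

1. *For all large $q$, $\dim_{\mathbb Q}V_k^-(q)>q^{1/12}$.*
2. *For every $\varepsilon>0$ there is $c>0$ with the following property. Choose any number fields $K_q\subset\mathbb C$ with $[K_q:\mathbb Q]\le q$. Then the $K_q$-span of $V_k^-(q)$ has dimension greater than $q^c$ for all but $O_{k,\varepsilon}(Q^\varepsilon)$ moduli $q\le Q$.*
3. *For all but $O_{k,\varepsilon}(Q^\varepsilon)$ moduli $q\le Q$, more than $q^c$ of the numbers $\mathrm{Cl}_k(2\pi a/q)$, $a\in\mathbb Z$, are linearly independent over $\mathbb Q$. Likewise, more than $q^c$ of the numbers $L(k,\chi)$, with $\chi$ modulo $q$ and $\chi(-1)=(-1)^{k+1}$, are linearly independent over $\mathbb Q(e^{2\pi\mathrm i/\varphi(q)})$.*

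These theorems do not identify a particular pair of manifolds with irrational volume ratio, or a particular tetrahedron. They do not prove the conjectures of Milnor and Chowla–Milnor in full.

### The method

We assemble a polyhedron from $j$ kinds of wedges around an axis, using $p_i\asymp Q$ wedges of the $i$-th kind. The wedges depend on one parameter $t$, and they close up at an algebraic value $t_p$ of degree $O(Q)$. This gives $Q^j$ special points on a fixed curve, far more than their degree.

By Schläfli's formula, the Legendre transform of the volume has algebraic Taylor coefficients at $t_p$, except for its constant term, which is the volume itself. If the volumes spanned a small space, an interpolation determinant built from these expansions would be nonzero and too small for its denominator.

Interpolation determinants are due to Laurent [Lau] and Bombieri–Pila [BP]. The use of many points on one curve follows the Schneider–Lang theorem and is related to the bounds in [BC, CDT]. The zero estimate is a form of Shidlovsky's lemma (compare [BB]), and the choice of an extremal submodule is the Harder–Narasimhan idea. The one deep arithmetic input is a theorem of Bombieri, Masser and Zannier, used only for Theorem A.

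Throughout, a prime denotes $d/dt$ and $\mathrm i=\sqrt{-1}$.

## 2. The determinant inequality

Let $N$ be a positive integer. An algebraic number $\gamma$ is **$N$-bounded** if $N\gamma$ is an algebraic integer and all conjugates of $\gamma$ have modulus at most $N$.

Put $d_0=1$ and $d_k=\operatorname{lcm}(1,\dots,k)$, so that $d_k=O(3^k)$. A series $\sum c_kz^k$ over a number field has **type $(N,\kappa)$** if:

- for some integer $c\ge1$, every $cN^kd_k^\kappa c_k$ is an algebraic integer;
- every conjugate series has radius of convergence at least $1/N$.

Let $\mathcal T(N,\kappa)$ be the $\mathbb C$-span of these series. It contains the constants and increases with $\kappa$. Directly from the definition,

$$\mathcal T(N,\kappa_1)\,\mathcal T(N,\kappa_2)\subset\mathcal T(N,\kappa_1+\kappa_2),\qquad \frac{df}{dz}\in\mathcal T(N,\kappa)\ \Rightarrow\ f\in\mathcal T(N,\kappa+1).\tag{1}$$

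Fix the following data:

- a disc $\Delta=\{|t-t_*|\le\rho\}$ with $|t_*|\le1$ and $0<\rho\le1$;
- a complex vector space $H$, of dimension $w$, of polynomials in $p\in\mathbb C^j$;
- a nonzero finitely generated $\mathbb Q[t]$-module $M$ of functions $F(t;p)$, holomorphic in $t$ near $\Delta$, with values in $H$;
- a set $P\subset\mathbb C^j$ of $r\ge1$ points, and algebraic numbers $t_p$ for $p\in P$;
- polynomials $A,B\in\mathbb Q[t]$ that vanish at no $t_p$.

The module $M$ is torsion-free, hence free. Let $n$ be its rank, and put

$$\operatorname{ev}(F)=\big(F(t_p;p)\big)_{p\in P}\in\mathbb C^P,\qquad \sigma=\dim_{\mathbb Q}\operatorname{ev}(M).$$

This dimension is finite because the $t_p$ are algebraic.

**Proposition 2.1.** *Assume the following.*

*(a) The $t_p$ are distinct, $|t_p-t_*|\le\rho/4$, and every nonzero element of $H$ vanishes at no more than $r/2$ points of $P$.*

*(b) $AF'\in M$ for all $F\in M$.*

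*(c) For each $p\in P$ there is $N_p\le N$ such that $t_p$ and $B(t_p)$ are $N_p$-bounded, and $F(t_p+B(t_p)z;p)\in\mathcal T(N_p,\kappa)$ for all $F\in M$.*

*Then, with $h=\log(8N/\rho)+\kappa\log3$,*

$$r^2\le 50\,w\,h\,\sigma\,(1+\sigma/n).$$

*Proof.* We introduce an integer $T\to\infty$. In this proof, implied constants may depend on everything except $T$.

**Step 1: an extremal submodule.** Put $\partial=A\,d/dt$. Among the nonzero $\partial$-stable submodules $W\subset M$, choose one that minimizes

$$\mu=s/m,\qquad s=\dim_{\mathbb Q}\operatorname{ev}(W),\quad m=\operatorname{rank}W.$$

Only finitely many ratios occur, so this is possible. We have $\mu\le\sigma/n$ and $s\le\sigma$.

Let $\operatorname{ev}_k(F)\in\mathbb C^P$ be the vector of coefficients of $z^k$ in the series $F(t_p+B(t_p)z;p)$. The space $\operatorname{ev}(W)$ is a $\mathbb Q[t]$-module. A polynomial vanishing at no $t_p$ acts on it injectively, hence bijectively. By induction, $A^kF^{(k)}\in W$ for $F\in W$. Therefore

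$$\operatorname{ev}_k(W)\subset\operatorname{ev}(W)\qquad(k\ge0).\tag{2}$$

The same holds for every $\partial$-stable submodule.

Let $P_0$ be the set of $p$ for which the coordinate map $\pi_p:\operatorname{ev}(W)\to\mathbb C$ is nonzero. If $p\notin P_0$, then (2) shows that $F(\cdot\,;p)\equiv0$ for all $F\in W$. Choose $F\in W$ and $t_0$ with $F(t_0;\cdot)\ne0$. Then (a) gives $|P_0|\ge r/2$.

The $\pi_p$ with $p\in P_0$ are $\mathbb C$-linearly independent in $\operatorname{Hom}_{\mathbb Q}(\operatorname{ev}(W),\mathbb C)$. Indeed, they are eigenvectors for the action of $t$, with the distinct eigenvalues $t_p$. In particular $\mu>0$.

**Step 2: a zero estimate.** Fix a basis $F_1,\dots,F_m$ of $W$. Let $\deg F$ be the largest degree of a coordinate of $F$. There is $c_0\ge0$ with $\deg\partial F\le\deg F+c_0$ for all $F\in W$. We claim that

$$0\ne F\in W,\quad \operatorname{ev}_k(F)=0\ \ (0\le k<T)\quad\Longrightarrow\quad \deg F\ge\mu(T-m)-mc_0.\tag{3}$$

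Let $u\le m$ be maximal such that $F,\partial F,\dots,\partial^{u-1}F$ are linearly independent over $\mathbb Q(t)$. Let $U_F$ be their $\mathbb Q[t]$-span, and let $U=W\cap\mathbb Q(t)U_F$. Then $U$ is $\partial$-stable of rank $u$, so $\dim\operatorname{ev}(U)\ge\mu u$.

By the Smith normal form, $\dim_{\mathbb Q}U/U_F$ is the degree of the gcd of the $u\times u$ minors of the coordinate matrix of $F,\dots,\partial^{u-1}F$. Thus

$$\dim_{\mathbb Q}U/U_F\le u(\deg F+mc_0).$$

Let $U_k\subset U$ be the common kernel of $\operatorname{ev}_0,\dots,\operatorname{ev}_{k-1}$. By (2), $\operatorname{ev}_k$ embeds $U_k/U_{k+1}$ in $\operatorname{ev}(U)$. This embedding is onto. To see this, take a squarefree $\Pi\in\mathbb Q[t]$ vanishing at all $t_p$. For $G\in U$ we have $\Pi^kG\in U_k$ and

$$\operatorname{ev}_k(\Pi^kG)=(B\Pi')^k\operatorname{ev}(G),$$

and $B\Pi'$ acts bijectively on $\operatorname{ev}(U)$. Hence $\dim U/U_k=k\dim\operatorname{ev}(U)$. Since $U_F\subset U_{T-m}$, we get $(T-m)\mu u\le u(\deg F+mc_0)$. This proves (3).

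**Step 3: a lower bound.** Put

$$L=\lfloor\mu(T-m)-mc_0\rfloor,\qquad \Omega=\exp\big(h(L+T)\big).$$

Then $L\le\mu T$ and $mL=sT-O(1)$.

The forms $\lambda\circ\pi_p$, with $\lambda:\mathbb C\to\mathbb Q$ a $\mathbb Q$-linear map, span the dual of $\operatorname{ev}(W)$. Choose a basis $\lambda_1,\dots,\lambda_s$ among them. Let $X$ be the rational matrix with entries

$$\lambda_a\big(\operatorname{ev}_k(t^lF_i)\big).$$

Its $sT$ rows are indexed by $(k,a)$ with $0\le k<T$. Its $mL$ columns are indexed by $(l,i)$ with $0\le l<L$. By (2) and (3), $X$ has full column rank.

Write each $F_i(t_p+B(t_p)z;p)$, once and for all, as a finite sum $\sum\omega f$ with $\omega\in\mathbb C$ and $f$ of type $(N_p,\kappa)$. Let $\gamma$ be the coefficient of $z^k$ in $(t_p+B(t_p)z)^lf$. It lies in a fixed number field, its conjugates are $O((2N)^{L+T})$, and $cN_p^{L+T}d_T^\kappa\gamma$ is integral for a fixed $c$. Each map $\gamma\mapsto\lambda(\omega\gamma)$ is a fixed $\mathbb Q$-linear form on that field.

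It follows that the entries of $X$ are $O(\Omega)$, and that each row has a common denominator $O(\Omega)$. So some maximal minor of $X$ has modulus at least $\Omega^{-sT}e^{-O(T)}$.

Now complete the $\pi_p$, $p\in P_0$, to a basis of $\operatorname{Hom}_{\mathbb Q}(\operatorname{ev}(W),\mathbb C)$ using some of the $\lambda_a$. Let $Y$ be the matrix defined like $X$ with this basis. Then $X=SY$, where $S$ is block diagonal with $T$ copies of a fixed matrix. All minors of $S$ are at most $e^{O(T)}$ in modulus, by Hadamard's inequality. By the Cauchy–Binet formula, some maximal minor $\mathcal D$ of $Y$ satisfies

$$|\mathcal D|\ge\Omega^{-sT}e^{-O(T)}.\tag{4}$$

**Step 4: an upper bound.** Call a row of $Y$ *analytic* if it comes from some $\pi_p$. The minor $\mathcal D$ omits only $O(1)$ rows, so it contains $J\ge rT/2-O(1)$ analytic rows.

Let $e_1,\dots,e_w$ be a basis of $H$. Expand each column function as

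$$t^lF_i(t;p)=\sum_{\nu\ge0}\sum_{g=1}^w R_{\nu,g}(l,i)\Big(\frac{t-t_*}{\rho}\Big)^{\nu}e_g(p).$$

Since $|t|\le2$ on $\Delta$, Cauchy's inequality gives $R_{\nu,g}(l,i)=O(2^L)$, uniformly in all indices.

The disc of radius $\rho/4$ about $t_p$ lies in $|t-t_*|\le\rho/2$. So the coefficient of $z^k$ in $((t_p+B(t_p)z-t_*)/\rho)^\nu$ has modulus at most $2^{-\nu}(4N/\rho)^k$. Each analytic row is therefore a sum over $(\nu,g)$ of multiples of the row vectors $R_{\nu,g}$, and the $(\nu,g)$ term has entries $O(2^{-\nu}\Omega)$.

Expand $\mathcal D$ multilinearly in its analytic rows. A term vanishes unless its $J$ pairs $(\nu,g)$ are distinct, and in that case $\sum\nu\ge J^2/(2w)-J$. Writing $2^{-\nu}=2^{-\nu/2}2^{-\nu/2}$, we see that the sum of $2^{-\sum\nu}$ over these terms is at most

$$2^{-J^2/(4w)+J/2}\Big(w\sum_{\nu\ge0}2^{-\nu/2}\Big)^J.$$

The remaining rows have entries $O(\Omega)$. Hence

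$$|\mathcal D|\le2^{-J^2/(4w)}\,\Omega^{sT}e^{O(T\log T)}.\tag{5}$$

Compare the logarithms of (4) and (5), divide by $T^2$, and let $T\to\infty$. This gives

$$\frac{r^2\log2}{16w}\le2sh(1+\mu).$$

Since $32/\log2<50$, the proposition follows. ∎

## 3. Schläfli families

Fix a disc $\Delta$ as above, a number field $K_0\subset\mathbb C$, and finitely many polynomials $f_\nu\in K_0[t]$ without zeros on $\Delta$. Choose holomorphic square roots $\sqrt{f_\nu}$, and let $R$ be the ring they generate over $K_0[t]$. Put $f=\prod f_\nu$. Let $A\in\mathbb Q[t]$ be the norm of $f$, so that $f$ divides $A$.

A **Schläfli family** consists of functions $\Phi,G_1,\dots,G_D$ of $(t;p)$, holomorphic in $t$ near $\Delta$ and polynomial of degree at most one in $p\in\mathbb C^j$, with two properties. First,

$$\Phi'=\xi_0+\sum_{i=1}^jp_i\xi_i,\qquad G_b'=\Phi\,\eta_b,\qquad\text{where } f\xi_i,\ f\eta_b\in R.\tag{6}$$

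Second, $G_1,\dots,G_D$ are algebraically independent over $\mathbb C(t,p)$.

**Proposition 3.1.** *Fix a Schläfli family and an integer $d\ge1$. Let $E\ge1$ be an integer. Let $P\subset\mathbb Q^j$ be a set of $r\ge1$ points such that no nonzero polynomial of degree at most $E$ vanishes at more than $r/2$ of them. Suppose that there are distinct algebraic numbers $t_p$, $p\in P$, such that:*

- *$|t_p-t_*|\le\rho/4$, $A(t_p)\ne0$ and $\Phi(t_p;p)=0$;*
- *$t_p$ has degree at most $\delta$ and is $N_p$-bounded, with $\log N_p\le\Lambda$;*
- *for each $p$, the numbers $G_1(t_p;p),\dots,G_D(t_p;p)$ span a $\mathbb Q$-space of dimension at most $d$.*

*Then, with an implied constant depending only on the family and on $d$,*

$$1\ll(\Lambda+E)\Big(\frac{\delta E^{j+d}}{r}+\delta^2E^{2d-D}\Big).\tag{7}$$

*Proof.* Let $M$ be the $R$-span of the monomials of total degree at most $E$ in $p_1,\dots,p_j,\Phi,G_1,\dots,G_D$. It is finitely generated over $\mathbb Q[t]$. It is stable under $A\,d/dt$, by (6) and because $R$ is stable. Let $H$ be the space of polynomials in $p$ of degree at most $E$. The monomials not involving $\Phi$ are linearly independent over $\mathbb Q(t)$. So

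$$w\ll E^j,\qquad n\gg E^{j+D}.$$

The values of $R$ at $t_p$ lie in a number field of degree $O(\delta)$. Since $\Phi(t_p;p)=0$, each $F(t_p;p)$ is a linear combination over this field of monomials of degree at most $E$ in $d$ numbers that depend only on $p$. Hence

$$\sigma\ll r\delta E^d.$$

We check condition (c) of Proposition 2.1 with $B=A$. Since $f_\nu$ divides $A$,

$$f_\nu(t+A(t)z)=f_\nu(t)\big(1+z\,g_\nu(t,z)\big)$$

for a fixed $g_\nu\in K_0[t,z]$. There is a fixed integer $C$ such that $t_p$, $A(t_p)$ and the coefficients of $g_\nu(t_p,z)$ are $\tilde N$-bounded, where $\tilde N=CN_p^C$.

The numbers $4^k\binom{\pm1/2}{k}$ are integers. Every conjugate of $z\,g_\nu(t_p,z)$ has modulus at most $1/3$ for $|z|\le1/(4\tilde N)$. So $(1+z\,g_\nu(t_p,z))^{\pm1/2}$ has type $(4\tilde N,0)$.

After the substitution $t=t_p+A(t_p)z$, the ring $R[1/f]$ therefore lies in $\mathcal T(4\tilde N,0)$. By (1) and (6), $\Phi$ lies in $\mathcal T(4\tilde N,1)$ and $G_b$ lies in $\mathcal T(4\tilde N,2)$. Thus (c) holds with $\kappa=2E$, and $h\ll\Lambda+E$. Proposition 2.1 now gives (7). ∎

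To check algebraic independence we use **Ostrowski's theorem** [Os]. Let $\mathbb F\supset\mathbb C$ be a field of meromorphic functions on a disc, closed under differentiation. If functions with derivatives in $\mathbb F$ are algebraically dependent over $\mathbb F$, then a nontrivial $\mathbb C$-linear combination of them lies in $\mathbb F$.

**Lemma 3.2.** *Let $s_1,\dots,s_D\in(0,1)$ be distinct. Let $\ell_b$ be a local primitive of a nonzero constant multiple of*

$$\frac{d\tau}{(1-\tau^2)\sqrt{1-s_b^2\tau^2}}.$$

*Then $\ell_1,\dots,\ell_D$ are algebraically independent over $\mathbb C(\tau)$.*

*Proof.* The square roots have disjoint sets of branch points, so they generate an extension $\mathbb F$ of $\mathbb C(\tau)$ of degree $2^D$. Its curve has one point over $\tau=1$ for each choice of signs of the square roots. The residues of $\sum c_b\,d\ell_b$ at these points are the sums $\sum\pm c_br_b$, with fixed $r_b\ne0$. If $\sum c_b\ell_b\in\mathbb F$, all these residues vanish, so all $c_b=0$. Apply Ostrowski's theorem. ∎

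We also use **Schläfli's formula** [M3]. In a smooth family of compact three-dimensional polyhedra of fixed combinatorial type, in curvature $\pm1$,

$$d\operatorname{vol}=\pm\tfrac12\sum_{\text{edges}}(\text{length})\;d(\text{dihedral angle}).$$

## 4. Hyperbolic volumes

Fix $d\ge1$ and put

$$j=d+5,\qquad D=2d+7,\qquad \alpha_i=\frac{\pi}{2i+6}\quad(1\le i\le j),\qquad \beta_b=\frac{\pi}{b+2}\quad(1\le b\le D).$$

Then $\alpha_i+\beta_b<\pi/2$, so $\cos\alpha_i>\sin\beta_b$. For $0<t<1$, define $\phi_i\in(0,\pi/2)$ and $\ell_b>0$ by

$$\sin\phi_i=t\cos\alpha_i,\qquad \sinh\ell_b=\frac{t\cos\beta_b}{\sqrt{1-t^2}}.$$

Then

$$\phi_i'=\frac{\cos\alpha_i}{\sqrt{1-t^2\cos^2\alpha_i}},\qquad \ell_b'=\frac{\cos\beta_b}{(1-t^2)\sqrt{1-t^2\sin^2\beta_b}}.\tag{8}$$

In particular, $\phi_i$ and $\ell_b$ extend holomorphically to $|t|<1$.

### 4.1. The wedges

Fix $i$ and $b$ and drop the subscripts. Work in the Klein model, the unit ball of $\mathbb R^3$. Put $u=\sqrt{1-t^2}$ and $z_0=\tanh\ell$. Consider the plane kite with vertices

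$$(0,0),\qquad (u\cos\phi,\pm u\sin\phi),\qquad (u/\cos\phi,0).$$

It has right angles at the two vertices $(u\cos\phi,\pm u\sin\phi)$. Form the Euclidean prism $\text{kite}\times[0,z_0]$. It has a top, a bottom, two *radial* faces meeting along the vertical axis, and two *outer* faces.

We have

$$1-z_0^2=\frac{1-t^2}{1-t^2\sin^2\beta},\qquad \frac{u^2}{\cos^2\phi}=\frac{1-t^2}{1-t^2\cos^2\alpha},$$

and therefore

$$u^2<1-z_0^2<u^2/\cos^2\phi<1.$$

So the vertex $v=(u/\cos\phi,0,z_0)$ lies outside the closed ball, while each of the other seven vertices $x$ satisfies $x\cdot v=|x|^2<1$.

Let $\mathcal K_{ib}(t)$ be the part of the prism where $x\cdot v\le1$. This truncation removes only the corner at $v$. A new vertex has the form $y=x+\lambda(v-x)$, with $x$ an old vertex and $0<\lambda<1$. It satisfies

$$|y|^2=|x|^2+\lambda^2|v-x|^2<|x|^2+\lambda|v-x|^2=y\cdot v=1.$$

Hence $\mathcal K_{ib}(t)$ is a compact hyperbolic polyhedron, and its combinatorial type does not depend on $t$.

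For unit vectors $n_1,n_2$, the hyperbolic dihedral angle $\theta$ between the half-spaces $x\cdot n_1\le c_1$ and $x\cdot n_2\le c_2$ satisfies

$$\cos\theta=\frac{c_1c_2-n_1\cdot n_2}{\sqrt{(1-c_1^2)(1-c_2^2)}}.$$

This gives all the dihedral angles:

- The radial faces meet at angle $2\phi$, along an edge of length $\ell$.
- For the two outer faces, $\cos\theta=(u^2-\cos2\phi)/t^2=\cos2\alpha$.
- For the top and an outer face, $\cos\theta=(u/t)\sinh\ell=\cos\beta$.
- At every other edge the numerator vanishes, so the angle is $\pi/2$.

Only the first angle varies with $t$. By Schläfli's formula, $V_{ib}(t)=\operatorname{vol}\mathcal K_{ib}(t)$ satisfies

$$V_{ib}'=-\ell_b\,\phi_i'.\tag{9}$$

So $V_{ib}$ also extends holomorphically to $|t|<1$.

### 4.2. The manifolds

Let $Q$ be a large integer and let $p\in(Q,2Q]^j\cap\mathbb Z^j$. Put

$$\Phi(t;p)=\sum_ip_i\phi_i(t)-\pi.$$

This function increases with $t$, and $\phi_i(t)\ge t\cos\alpha_i$. So it has a unique zero $t_p$ in $(0,1)$, and $t_p\le4/Q$.

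Arrange $p_1$ copies of $\mathcal K_{1b}(t_p)$, then $p_2$ copies of $\mathcal K_{2b}(t_p)$, and so on, around the vertical axis. Their angles at the axis add up to $2\pi$. Their radial faces are all the same rectangle $[0,u]\times[0,z_0]$, so they fit together. Call the union $\mathcal P(p,b)$.

Before truncation, the union is a Euclidean right prism over a convex polygon circumscribed about the circle of radius $u$. Each half-space $x\cdot v\ge1$ meets this prism in a convex set that contains $v$ and misses the radial faces of the wedge containing $v$. That set therefore lies in that wedge. So $\mathcal P(p,b)$ is the intersection of the prism with the half-spaces $x\cdot v\le1$. It is a compact convex polyhedron with dihedral angles $\pi/2$, $\pi/(i+3)$ and $\pi/(b+2)$.

By Poincaré's theorem, the reflections in its faces generate a discrete group with fundamental domain $\mathcal P(p,b)$. By Selberg's lemma, this group has a torsion-free orientation-preserving subgroup of finite index (see [Ra, Chapter 7] for both facts). Thus a positive integer multiple of $\operatorname{vol}\mathcal P(p,b)$ is the volume of a closed orientable hyperbolic 3-manifold.

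Since $d$ is arbitrary, Theorem A follows from the next statement.

**Theorem 4.1.** *For all but $O_d(Q^{j-1/2})$ of the $Q^j$ vectors $p$, the numbers*

$$\operatorname{vol}\mathcal P(p,1),\ \dots,\ \operatorname{vol}\mathcal P(p,2d+7)$$

*span a $\mathbb Q$-vector space of dimension greater than $d$.*

### 4.3. The points $t_p$

We use the following result.

**Theorem** (Bombieri–Masser–Zannier [BMZ, Theorems 1 and 2]). *Let $\mathcal C\subset\mathbb G_m^j$, $j\ge2$, be an irreducible curve over $\overline{\mathbb Q}$ that lies in no translate of a proper subtorus. The algebraic points of $\mathcal C$ lying in some proper algebraic subgroup have bounded Weil height. Only finitely many points of $\mathcal C$ lie in some algebraic subgroup of codimension at least two.*

**Lemma 4.2.** *For large $Q$, the $t_p$ are distinct algebraic numbers of degree $O_d(Q)$. Each is $N_p$-bounded with $\log N_p=O_d(Q)$.*

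*Proof.* The algebraic functions

$$x_i(t)=e^{\mathrm i\phi_i(t)}=\sqrt{1-t^2\cos^2\alpha_i}+\mathrm i\,t\cos\alpha_i$$

parametrize a branch of an irreducible curve $\mathcal C\subset\mathbb G_m^j$ defined over a number field. Suppose that $\sum n_i\phi_i$ is constant. The Taylor coefficients of (8) then give $\sum n_i\cos^{2k+1}\alpha_i=0$ for all $k\ge0$, so all $n_i=0$ by Vandermonde's determinant. Hence $\mathcal C$ lies in no translate of a proper subtorus.

The point $x(t_p)$ is a zero of $1+\prod x_i^{p_i}$. This is a nonconstant function on $\mathcal C$ of degree $O(Q)$, defined over a fixed number field. So $x(t_p)$ is algebraic of degree $O(Q)$. It satisfies $\prod x_i^{2p_i}=1$, so its height is $O(1)$.

The same bounds hold for $t_p=(x_1-x_1^{-1})/(2\mathrm i\cos\alpha_1)$. Its minimal polynomial over $\mathbb Z$ therefore has Mahler measure $e^{O(Q)}$. This bounds both the leading coefficient and the roots, and gives the claim about $N_p$.

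Finally, suppose $t_p=t_{\tilde p}$ with $p\ne\tilde p$. Since $\sum p_i\phi_i=\sum\tilde p_i\phi_i=\pi$ at this point, the two vectors are not proportional. So $x(t_p)$ lies in a subgroup of codimension two, and $t_p$ belongs to a fixed finite set. This is impossible for large $Q$, because $0<t_p\le4/Q$. ∎

### 4.4. Proof of Theorem 4.1

Define

$$G_b(t;p)=\sum_ip_iV_{ib}(t)+\Phi(t;p)\,\ell_b(t).$$

By (9) and the definition of $t_p$,

$$G_b'=\Phi\,\ell_b',\qquad G_b(t_p;p)=\operatorname{vol}\mathcal P(p,b).$$

Take $\Delta=\{|t|\le1/2\}$. Let $K_0$ contain all $\cos\alpha_i$ and $\cos\beta_b$. Let the $f_\nu$ be $1-t^2$, the $1-t^2\cos^2\alpha_i$, and the $1-t^2\sin^2\beta_b$. Then (6) holds by (8). Also $A(0)=1$, so for large $Q$ we have $A(t_p)\ne0$ and $|t_p|\le\rho/4$.

The $G_b$ are algebraically independent over $\mathbb C(t,p)$. Indeed, $G_b(t;0)=-\pi\ell_b(t)$. The terms of lowest degree in $p$ of a nontrivial polynomial relation would therefore give a nontrivial relation among the $\ell_b$ over $\mathbb C(t)$, contrary to Lemma 3.2. So we have a Schläfli family.

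Let $P$ be the set of vectors $p$ for which the span has dimension at most $d$. Put $r=|P|$ and $E=\lfloor\sqrt Q\rfloor$. We may assume $r\ge2EQ^{j-1}$. By the Schwartz–Zippel bound, a nonzero polynomial of degree at most $E$ vanishes at no more than $EQ^{j-1}\le r/2$ points of the grid.

By Lemma 4.2, Proposition 3.1 applies with $\delta,\Lambda\ll Q$. It gives

$$1\ll\frac{Q^{2+(j+d)/2}}{r}+Q^{3+d-D/2}=\frac{Q^{j-1/2}}{r}+Q^{-1/2}.$$

Hence $r\ll Q^{j-1/2}$. This proves Theorem 4.1 and Theorem A. ∎

## 5. Spherical tetrahedra

Fix $d\ge1$. In this section put $D=6d+10$ and $\beta_b=\pi/2-\pi/(b+6)$ for $1\le b\le D$. Consider the matrix

$$\begin{pmatrix}1&-\cos\phi&0&0\\-\cos\phi&1&-\frac12&0\\0&-\frac12&1&-\cos\beta_b\\0&0&-\cos\beta_b&1\end{pmatrix}.$$

Its leading minors are $1$, $\sin^2\phi$, $\sin^2\phi-\frac14$ and $\sin^2\phi\sin^2\beta_b-\frac14$. They are positive for $\phi$ near $\pi/3$. So the matrix is the Gram matrix of the face normals of a spherical tetrahedron $\mathcal S_b(\phi)$, with dihedral angles $\phi,\ \pi/3,\ \beta_b,\ \pi/2,\ \pi/2,\ \pi/2$.

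**Theorem 5.1.** *There is an open interval $I\ni1/3$, depending on $d$, with the following property. For all but $O_d(Q^{3/2})$ fractions $x\in I$ with denominator at most $Q$, the numbers $\operatorname{vol}\mathcal S_b(\pi x)$, $1\le b\le D$, span a $\mathbb Q$-space of dimension greater than $d$.*

There are $\gg Q^2$ such fractions, so Theorem B follows.

*Proof.* Let $\ell_b$ be the length of the edge with angle $\phi$, and put $\tau=2\sin\phi$. Three cofactors of the Gram matrix are

$$C_{33}=\sin^2\phi,\qquad C_{44}=\sin^2\phi-\tfrac14,\qquad C_{34}=\cos\beta_b\sin^2\phi.$$

Therefore

$$\cos\ell_b=\frac{C_{34}}{\sqrt{C_{33}C_{44}}}=\frac{\tau\cos\beta_b}{\sqrt{\tau^2-1}},\qquad \frac{d\ell_b}{d\tau}=\frac{\cos\beta_b}{(\tau^2-1)\sqrt{\tau^2\sin^2\beta_b-1}}.$$

By Schläfli's formula, $V_b=\operatorname{vol}\mathcal S_b$ satisfies $dV_b=\frac12\ell_b\,d\phi$.

Use the coordinate $t=e^{\mathrm i\phi}$, so that $\tau=-\mathrm i(t-t^{-1})$. Let the $f_\nu$ be the polynomials

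$$t,\qquad f_0=t^2(\tau^2-1),\qquad f_b=t^2(\tau^2\sin^2\beta_b-1).$$

Let $K_0$ contain $\mathrm i$ and all $\cos\beta_b$. Choose a disc $\Delta$ about $t_*=e^{\mathrm i\pi/3}$ so small that these polynomials have no zeros on it and $\phi,\ell_b,V_b$ are holomorphic near it. Take $j=1$, write $x$ for the parameter, and put

$$\Phi(t;x)=\phi-\pi x,\qquad G_b(t;x)=V_b-\tfrac12\Phi\,\ell_b.$$

Then (6) holds, because

$$\Phi'=-\frac{\mathrm i}{t},\qquad G_b'=-\tfrac12\Phi\,\ell_b',\qquad \ell_b'=-\frac{\mathrm i\cos\beta_b\;t(t^2+1)}{f_0\sqrt{f_b}}.$$

By Lemma 3.2, the $\ell_b$ are algebraically independent over $\mathbb C(\tau)$, hence over its algebraic extension $\mathbb C(t)$. The coefficient of $x$ in $G_b$ is $\pi\ell_b/2$. Given a nontrivial relation among $x,G_1,\dots,G_D$ over $\mathbb C(t)$, its homogeneous part of top degree would vanish at $(1,\pi\ell_1/2,\dots,\pi\ell_D/2)$. That is impossible, so we have a Schläfli family.

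Let $I=\{x:|\pi x-\pi/3|<\rho/4\}$ and $t_x=e^{\mathrm i\pi x}$. For a fraction $x\in I$ with denominator at most $Q$, the number $t_x$ is a root of unity of degree at most $2Q$, and it is $1$-bounded. Moreover $\Phi(t_x;x)=0$ and $G_b(t_x;x)=\operatorname{vol}\mathcal S_b(\pi x)$.

Let $P$ be the set of exceptional fractions, omitting the $O(1)$ with $A(t_x)=0$. Put $r=|P|$ and $E=\lfloor Q^{1/(2d+4)}\rfloor$. We may assume $r\ge2E$. Proposition 3.1, with $\Lambda=0$ and $\delta=2Q$, gives

$$1\ll\frac{QE^{d+2}}{r}+Q^2E^{-4d-9}\ll\frac{Q^{3/2}}{r}+\frac1E.$$

Hence $r\ll Q^{3/2}$. ∎

## 6. Proof of Theorem C

Fix $k\ge2$. For $a$ modulo $q$ put

$$Z_q(a)=\sum_{\substack{n\ge1\\n\equiv a}}n^{-k}-(-1)^k\sum_{\substack{n\ge1\\n\equiv-a}}n^{-k}.$$

The $Z_q(a)$ with $(a,q)=1$ span $V_k^-(q)$. By the distribution relations, every $Z_q(a)$ lies in this space [LL, §4].

On $\mathbb C\setminus[0,\infty)$ put $\mathcal L_m(t)=\operatorname{Li}_m(t)-(-1)^m\operatorname{Li}_m(1/t)$. Then $t\mathcal L_m'=\mathcal L_{m-1}$ and $\mathcal L_0=(1+t)/(1-t)$. On the whole unit circle, $\mathcal L_k(e^{\mathrm i\theta})$ is given by its convergent series. It equals $2\mathrm i\,\mathrm{Cl}_k(\theta)$ for even $k$ and $2\,\mathrm{Cl}_k(\theta)$ for odd $k$. For $\omega^q=1$,

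$$\mathcal L_k(\omega)=\sum_{a\bmod q}Z_q(a)\,\omega^a.\tag{10}$$

**The module.** Fix an integer $E\ge1$, and let $2\le D\le2\sqrt Q$. Implied constants below depend only on $k$ and $E$. Let $\Delta$ have centre $e^{\mathrm i\pi/D}$ and radius $1/D$. On $\Delta$ we have $\pi/(2D)\le\arg t\le3\pi/(2D)$, so $t^b\notin[0,\infty)$ for $1\le b\le D$. Put

$$\Phi(t;x)=\log t-2\pi\mathrm ix,\qquad G_b(t;x)=\sum_{\nu=0}^{k-1}\frac{(-b\Phi)^\nu}{\nu!}\,\mathcal L_{k-\nu}(t^b).$$

The derivative telescopes:

$$G_b'=\frac{b\,(-b\Phi)^{k-1}}{(k-1)!}\cdot\frac{1+t^b}{t(1-t^b)}.\tag{11}$$

Let $M$ be the $\mathbb Q[t]$-span of the monomials $\Phi^{m_0}G_1^{m_1}\cdots G_D^{m_D}$ with

$$m_0+(k-1)(m_1+\dots+m_D)\le(k-1)E.$$

It is stable under $A\,d/dt$, where $A=t\prod_{b\le D}(1-t^b)$. Let $H$ be the space of polynomials in $x$ of degree at most $(k-1)E$, so that $w\ll1$.

The function $\mathcal L_1(t^b)$ has a rational derivative with nonzero residue at $e^{2\pi\mathrm i/b}$. The corresponding derivatives for smaller $b$ are regular there. By Ostrowski's theorem, the $\mathcal L_1(t^b)$ are algebraically independent over $\mathbb C(t)$. Each $G_b$ has degree $k-1$ in $x$, with leading coefficient a nonzero multiple of $\mathcal L_1(t^b)$. Taking top-degree parts of a relation shows that the $G_b$ are algebraically independent over $\mathbb C(t)$ too. Hence $n\gg D^E$.

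**The points.** Let $\mathcal Q$ be a nonempty set of moduli in $[Q,2Q]$. Let $P$ consist of the reduced fractions $x=a/q$ with $q\in\mathcal Q$ and

$$\Big|x-\frac1{2D}\Big|\le\frac1{8\pi D}.$$

Put $t_x=e^{2\pi\mathrm ix}$. By inclusion–exclusion, each $q$ contributes $\varphi(q)/(4\pi D)$ fractions, with an error bounded by the number of divisors of $q$. Thus

$$r\ge|\mathcal Q|\,Q^{1-o(1)}/D,$$

and condition (a) of Proposition 2.1 holds for large $Q$.

For condition (c), take $B=1$ and $N_x=qD$. Since $t_x^b$ is a $q$-th root of unity different from $1$, the number $q/(1-t_x^b)$ is an algebraic integer. Every conjugate of $t_x$ is at distance at least $1/(qD)$ from the $b$-th roots of unity. So the expansions of $1/t$ and $1/(1-t^b)$ at $t_x$ have type $(qD,0)$. By (1) and (11), condition (c) holds with $\kappa=kE$. Hence $h\ll\log Q$.

**The values.** We have $\Phi(t_x;x)=0$ and $G_b(t_x;x)=\mathcal L_k(t_x^b)$. Suppose that for each $q\in\mathcal Q$ the $K_q$-span of $V_k^-(q)$ has dimension at most $d$, and choose a basis of it.

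Fix $q$ and $F\in M$. By (10), for all $x\in P$ with denominator $q$,

$$F(t_x;x)=\sum_v v\,u_v(t_x).$$

Here $v$ runs over the at most $(d+1)^E$ monomials of degree at most $E$ in that basis, and $u_v\in K_q[t]/(t^q-1)$ does not depend on $x$. Therefore

$$\sigma\le\Sigma:=(d+1)^E\sum_{q\in\mathcal Q}q\,[K_q:\mathbb Q].$$

Proposition 2.1 now yields

$$|\mathcal Q|^2\,Q^{2-o(1)}D^{-2}\ll\Sigma\,(1+\Sigma/D^E).\tag{12}$$

**Part 1.** Suppose $\dim V_k^-(q)\le q^{1/12}$. Take $\mathcal Q=\{q\}$, $Q=q$, $K_q=\mathbb Q$, $E=5$ and $D=\lceil q^{17/60}\rceil$. Then $\Sigma\ll q^{17/12}\le D^5$. So (12) gives $q^{86/60-o(1)}\ll q^{85/60}$, which is false for large $q$.

**Part 2.** We may assume $\varepsilon<1$. Put

$$\vartheta=\varepsilon/4,\qquad E=\lceil4/\vartheta\rceil,\qquad c=\vartheta/E,\qquad D=\lceil Q^\vartheta\rceil.$$

Let $\mathcal Q$ be the set of exceptional moduli in $[Q,2Q]$, and take $d=(2Q)^c$. Then

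$$\Sigma\ll|\mathcal Q|\,Q^{2+\vartheta}\ll Q^4\le D^E.$$

So (12) gives $|\mathcal Q|\le Q^{3\vartheta+o(1)}$. Summing over dyadic intervals proves the claim.

**Part 3.** First take $K_q=\mathbb Q(e^{2\pi\mathrm i/q})$. By Fourier inversion of (10), the $K_q$-span of the $\mathcal L_k(\omega)$, $\omega^q=1$, contains $V_k^-(q)$. Part 2 then gives the claim for Clausen values.

Next take $K_q=\mathbb Q(e^{2\pi\mathrm i/\varphi(q)})$. For a character $\chi$ modulo $q$,

$$\sum_{a\bmod q}\chi(a)Z_q(a)=\big(1-(-1)^k\chi(-1)\big)L(k,\chi).$$

By orthogonality, the $L(k,\chi)$ with $\chi(-1)=(-1)^{k+1}$ have the same $K_q$-span as $V_k^-(q)$. Part 2 completes the proof. ∎

## References

[BB] D. Bertrand, F. Beukers, *Équations différentielles linéaires et majorations de multiplicités*, Ann. Sci. École Norm. Sup. 18 (1985), 181–192.

[BC] J.-B. Bost, F. Charles, *Quasi-projective and formal-analytic arithmetic surfaces*, arXiv:2206.14242.

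[BMZ] E. Bombieri, D. Masser, U. Zannier, *Intersecting a curve with algebraic subgroups of multiplicative groups*, Int. Math. Res. Notices 1999, no. 20, 1119–1140.

[BP] E. Bombieri, J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989), 337–357.

[CDT] F. Calegari, V. Dimitrov, Y. Tang, *The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$*, arXiv:2408.15403.

[CS] J. Cheeger, J. Simons, *Differential characters and geometric invariants*, Lecture Notes in Math. 1167, Springer, 1985, 50–80.

[JKS] J. Jorgenson, A. Karlsson, L. Smajlović, *The resolvent kernel on the discrete circle and twisted cosecant sums*, arXiv preprint, 2023.

[KR] A. Kolpakov, S. Robins, *Spherical tetrahedra with rational volume, and spherical Pythagorean triples*, arXiv:1811.06598.

[La] L. Lai, *The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$*, arXiv:2610.06838.

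[Lau] M. Laurent, *Sur quelques résultats récents de transcendance*, Astérisque 198–200 (1991), 209–230.

[LL] L. Lai, J. Li, *A partial result towards the Chowla–Milnor conjecture*, arXiv:2505.12687.

[M1] J. Milnor, *Hyperbolic geometry: the first 150 years*, Bull. Amer. Math. Soc. 6 (1982), 9–24.

[M2] J. Milnor, *On polylogarithms, Hurwitz zeta functions, and the Kubert identities*, Enseign. Math. 29 (1983), 281–322.

[M3] J. Milnor, *The Schläfli differential equality*, in Collected Papers, Vol. 1, Publish or Perish, 1994.

[Ne] W. D. Neumann, *Hilbert's 3rd problem and invariants of 3-manifolds*, Geom. Topol. Monogr. 1 (1998), 383–411.

[OA] OpenAI, *Catalan's constant is irrational*, preprint, September 2026.

[Os] A. Ostrowski, *Sur les relations algébriques entre les intégrales indéfinies*, Acta Math. 78 (1946), 315–318.

[Ra] J. G. Ratcliffe, *Foundations of Hyperbolic Manifolds*, Graduate Texts in Math. 149, Springer.

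[Th] W. P. Thurston, *Three dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982), 357–381.
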